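\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathbb I}
\newcommand{\E}{\mathbf E^\imath}
\newcommand{\tE}{\widetilde{\mathbf E}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\tS}{\widetilde{\mathcal S}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
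\newcommand{\cL}{\mathcal L}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Double affine Hecke algebras via iHall algebras]{Double affine Hecke algebras of type $C^\vee C$\\ via {\rm i}Hall algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The iHall algebras of quivers and of weighted projective lines are known to realize iquantum groups. We determine the spherical iHall algebra of an ordinary elliptic curve. It is a specialization of a two-parameter algebra $\E$ with a Drinfeld type presentation. For generic $(q,t)$, we prove that the spherical double affine Hecke algebra of type $C^\vee C_n$ is a quotient of $\E$, for every rank $n$ and all Askey--Wilson parameters for which it is defined, and that $\E$ is the stable limit of these algebras. This is the counterpart for Koornwinder polynomials of the theorem of Schiffmann and Vasserot on the elliptic Hall algebra. As an application, $PSL_2(\Z)$ acts on $\E$. The abelianization of $\E$ is the character ring of $\mathrm{Spin}_8$, and the induced action on it is triality.
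\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective curve over a finite field. After Ringel's construction of quantum groups from quivers \cite{Rin90}, Kapranov \cite{Ka97} studied the Hall algebra of coherent sheaves on $X$, and found quantum affine $\mathfrak{sl}_2$ in genus zero. In genus one, Burban and Schiffmann \cite{BS12} obtained the elliptic Hall algebra, which has two parameters and an action of $SL_2(\Z)$. Schiffmann and Vasserot \cite{SV11} proved that it maps onto the spherical double affine Hecke algebra (DAHA) of $GL_n$ for every $n$, and that it is the stable limit of these algebras. Their theorem is the bridge between Hall algebras and Macdonald polynomials.

For the other classical root systems, Macdonald polynomials are special cases of Koornwinder polynomials \cite{Ko92}. These are governed by the DAHA of type $C^\vee C_n$ of Noumi and Sahi \cite{No95,Sa99}, which depends on $q$, $t$ and four Askey--Wilson parameters. One would like to have a Hall algebra that plays the same role for this family. To our knowledge none has been found.

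Lu and Wang \cite{LW22} introduced iHall algebras in order to realize iquantum groups, the coideal subalgebras occurring in quantum symmetric pairs. The iHall algebra of the projective line gives the $q$-Onsager algebra \cite{LRW23}, and weighted projective lines are treated in \cite{LR24}. Recently, Lu and Zhao \cite{LZ25} identified the iHall algebra of a Dynkin quiver with the iHopf algebra \cite{CLPRW} of its Hall algebra. This expresses the iHall product through the Hall product, the coproduct and Green's pairing, and they used it to realize the whole quantum symmetric pair.

We take this description of the product as our starting point and apply it in genus one. Our aim is to show that the iHall algebra of an elliptic curve is the missing Hall algebra of type $C^\vee C$. We now describe the results.

In Definition \ref{def:E} we introduce an algebra $\E$ with generators $B_d$ ($d\in\Z$) and $H_m$ ($m\ge1$). It depends symmetrically on parameters $q_1,q_2,q_3$ with $q_1q_2q_3=1$. Theorem \ref{thm:Hall} says that when $q_1,q_2$ are the Frobenius eigenvalues of an ordinary elliptic curve $X$, the algebra $\E$ is the spherical iHall algebra of $X$. Here $B_d$ is, up to a scalar, the sum of the line bundles of degree $d$, and the $H_m$ come from torsion sheaves.

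Let $\SH_n$ be the spherical DAHA of type $C^\vee C_n$ with $q=q_1$, $t=q_2^{-1}$ and any Askey--Wilson parameters $a_1,\dots,a_4$ for which it is defined. Our main result, Theorem \ref{thm:main}, holds both for generic $q_1,q_2$ and for the parameters of an ordinary curve. It gives surjective algebra homomorphisms
\[
\Phi_n:\E\longrightarrow\SH_n\qquad(n\ge1)
\]
such that every nonzero element of $\E$ has nonzero image for all large $n$. Up to scalars and additive constants, $\Phi_n(B_0)$ is the Koornwinder operator and $\Phi_n(H_m)$ is multiplication by $\sum_i(x_i^m+x_i^{-m})$. In this sense $\E$ is the stable limit of the $\SH_n$. Two consequences are hard to see on the Hecke side: the stable limit does not depend on $a_1,\dots,a_4$, and it is symmetric in $q$, $t^{-1}$ and $t/q$.

The four parameters reappear as one-dimensional representations. We prove in Theorem \ref{thm:modular} that the Fourier--Mukai transform yields an action of $PSL_2(\Z)$ on $\E$, also for generic parameters. By Theorem \ref{thm:triality}, the abelianization of $\E$ is the character ring of $\mathrm{Spin}_8$, and the modular group acts on it by triality. This matches the $D_4$ symmetry known in rank one \cite{Ob04}.

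The delicate point is the cubic relation of $\E$, which we do not verify on difference operators by calculation. The Hall algebra shows that its left-hand side is supported, for the adjoint action of the $H_m$, on the wheel locus of the shuffle algebra. No nonzero difference operator has such a support. A density argument then passes from elliptic curves to generic parameters.

Several earlier ideas enter. We rely on the presentation and the shuffle description of the elliptic Hall algebra \cite{Sch12,SV12,Ne14,Ne23,NSS}. Our difference operators have the shape introduced in \cite{GKLO}; see \cite{FHHSY} for Macdonald operators and \cite{LWW} for twisted Yangians. The proof of surjectivity follows the generation of Coulomb branches by dressed minuscule operators \cite{BFN}, and a Coulomb branch interpretation of $\SH_n$ is proposed in \cite{Yo25}. Two known algebras are close to $\E$. The Kauffman skein algebra of the torus \cite{MPS} has commutators of the form \eqref{R1}, but it lacks the second parameter. The comodule algebra of \cite{FJMV} has a quadratic relation resembling \eqref{R2}, with correction terms supported on $z/w=\mathrm{const}$, whereas ours are supported on $zw=1$.

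The sections are arranged in the following way. Section \ref{sec:shuffle} recalls the shuffle algebra and defines $\E$. Section \ref{sec:Hall} computes the spherical iHall algebra of an elliptic curve. Section \ref{sec:DAHA} proves the main theorem. Section \ref{sec:modular} treats the modular group and the one-dimensional representations.

\section{Shuffle algebras and the algebra $\E$}\label{sec:shuffle}

\subsection{Parameters}
All algebras are over $\C$. Let $q_1,q_2,q_3\in\C^\times$ with $q_1q_2q_3=1$. The triple is a \emph{Weil triple} if two of its members are the Frobenius eigenvalues of an ordinary elliptic curve over a finite field. It is \emph{admissible} if it is a Weil triple or if $q_1,q_2$ are algebraically independent over $\mathbb Q$. We always assume that it is admissible.

In both cases $q_1,q_2$ are multiplicatively independent. For a curve, a relation between the two eigenvalues would make their ratio a root of unity, and the curve would be supersingular. Hence the powers $(q_1^m,q_2^m)$, $m\geq 1$, are Zariski dense in $(\C^\times)^2$. Extending the finite field replaces a Weil triple by its powers, so \emph{Weil triples are Zariski dense} among all triples.

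Put $\kappa_m=\prod_{a=1}^3(1-q_a^m)$, $\kappa=\kappa_1$, and
\[
g(z,w)=\prod_{a=1}^3(z-q_aw),\qquad
\xi(s)=\sum_{m\ge0}\xi_ms^m=\prod_{a=1}^3\frac{1-q_as}{1-q_a^{-1}s}=\exp\sum_{m\ge1}\frac{\kappa_m}{m}s^m .
\]

\subsection{The shuffle algebra}
Let $\cP_k=\C[z_1^{\pm1},\dots,z_k^{\pm1}]$, and let $R_k$ be its subring of symmetric elements. Under concatenation of monomials, $\cP=\bigoplus_k\cP_k$ is the free algebra on the elements $z_1^d$, $d\in\Z$. Define
\[
\Sh:\cP_k\longrightarrow R_k,\qquad \Sh(P)=\sum_{\sigma\in\mathfrak S_k}\sigma\Big(P\prod_{i<j}\frac{g(z_i,z_j)}{z_i-z_j}\Big).
\]
The kernel of $\Sh$ is a two-sided ideal, and $\cS=\cP/\Ker\Sh$ is the \emph{shuffle algebra}. Since $g(z_1,z_2)$ and $g(z_2,z_1)$ are coprime, the kernel in degree two is $g(z_2,z_1)R_2$. Let $\tS$ be the quotient of $\cP$ by the ideal generated by this space. The graded pieces $\tS_k$ and $\cS_k$ are $R_k$-modules, and they coincide for $k\le2$.

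A \emph{wheel} is a set $\{z,q_az,q_aq_bz\}$ with $a\ne b$. The wheels form a reduced subscheme $\cW\subset\Spec R_3$, which is a disjoint union of two copies of $\C^\times$. Put
\[
\omega=\frac{z_2}{z_3}-\frac{z_3}{z_2}-\frac{z_1}{z_2}+\frac{z_2}{z_1}\in\cP_3 .
\]

\begin{lemma}[\cite{Sch12,Ne14,Ne23,NSS}]\label{lem:known}
\begin{enumerate}
\item $\Sh(\cP_k)$ consists of the elements of $R_k$ that vanish whenever three of the variables form a wheel.
\item The kernel of $\tS\to\cS$ is the two-sided ideal generated by $\cN:=R_3\,\omega\subset\tS_3$.
\end{enumerate}
\end{lemma}

For algebraically independent parameters, (1) is proved in \cite{Ne14} and (2) in \cite{Sch12}. For Weil triples, (1) is proved in \cite{Ne23}, and (2) is the genus one case of the presentation in \cite{NSS} for curves with distinct Weil numbers.

\begin{lemma}\label{lem:N}
The ideal of $\cW$ annihilates $\cN$.
\end{lemma}

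\begin{proof}
We complete at a point $p\in\Spec R_3$. Then $\cP_3$ becomes a direct sum of complete local rings $\cO_u$, indexed by the distinct orderings $u=(u_1,u_2,u_3)$ of the coordinates of $p$. If $u_i\ne u_{i+1}$ and $g(u_{i+1},u_i)\ne0$, the quadratic relation in positions $i,i+1$ expresses $\cO_u$ through $\cO_{s_iu}$.

Suppose that $p$ is not a wheel. Then the arrows $y\to q_ay$ form no cycle among its coordinates. So the coordinates can be ordered in such a way that $g(x,y)\ne0$ whenever $x\le y$, and $\tS_3$ is generated by $\cO_u$ for the increasing $u$. Modulo the maximal ideal of $p$, this ring is the coinvariant algebra of the stabilizer of $u$. By the Schubert basis, that algebra is spanned by its top degree and by homogeneous elements fixed by some $s_i$ in the stabilizer. The product of such an element with the unit $g(z_{i+1},z_i)$ is a relation. Descending induction on the degree shows that the fibre of $\tS_3$ at $p$ has dimension at most one. The completed module is therefore cyclic. It maps onto a nonzero ideal of a domain, so the map is injective. Thus $\cN$ vanishes at $p$.

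Suppose that $p$ is a wheel. Each $\cO_u$ is then free of rank one over the completion of $R_3$. For each pair of coordinates, exactly one of the two values of $g$ vanishes. Let $\lambda_1,\lambda_2,\lambda_3$ be the vanishing linear factors; they generate the ideal of $\cW$. After rescaling by units, the six generators can be labelled $e_i,e_{ij}$ so that $\Sh(e_i)=\lambda_i$ and $\Sh(e_{ij})=\lambda_i\lambda_j$. The quadratic relations read $e_{ij}=\lambda_je_i=\lambda_ie_j$. Hence $\cN$ is the first Koszul homology of $(\lambda_1,\lambda_2,\lambda_3)$, and the $\lambda_i$ annihilate it.
\end{proof}

For $m\ge1$ put $\pi_m=\sum_i(z_i^m-z_i^{-m})\in R_k$. For a finite set $Z$ of nonzero elements of a field, the values of all the $\pi_m$ on $Z$ determine the divisor
\[
\operatorname{div}Z=\sum_{z\in Z}\big([z]-[z^{-1}]\big).
\]

\begin{lemma}\label{lem:wheel}
\begin{enumerate}
\item No wheel is stable under $z\mapsto z^{-1}$.
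\item The ring $\cO(\cW)$ is finite over the subalgebra generated by the $\pi_m$.
\item The ring $\cO(\cW)$ is generated by the $\pi_m$ and $(z_1z_2z_3)^{\pm1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A stable set of three elements has the form $\{y^{-1},\pm1,y\}$, so two of its three cyclic ratios are equal. The cyclic ratios of a wheel are distinct.

(2) On a component of $\cW$ we have $\pi_m=\alpha_mz^m-\alpha_{-m}z^{-m}$ with $\alpha_m=1+q_a^m+(q_aq_b)^m$. By the density of the powers, $\alpha_m\alpha_{-m}\ne0$ for some $m$. So $z^{\pm1}$ is integral over $\C[\pi_m]$.

(3) The map $z_1z_2z_3:\cW\to\C^\times$ is finite and unramified. It is therefore enough to show that the $\pi_m$ separate points. Let $Z\ne Z'$ be wheels with the same divisor. Then $Z\setminus Z'$ and $Z'\setminus Z$ are stable under inversion and have the same size. Size three is excluded by (1). Size one would give $\{1\}$ and $\{-1\}$, but $-1$ is not in the group generated by the $q_a$. In size two, $Z=\{y^{-1},y,u\}$ with $u\in Z'$, and we may assume $y^2=q_a$ and $u=q_by$, where $\{a,b,c\}=\{1,2,3\}$. Then $u^2=q_b/q_c$. So $u$ determines $b$, and hence $y$. The same applies to $Z'$, giving $Z=Z'$, a contradiction.
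\end{proof}

\subsection{The algebra $\E$}
Given elements $B_d$ of an algebra, let $P\mapsto B[P]$ be the linear map with $B[z_1^{d_1}\cdots z_k^{d_k}]=B_{d_1}\cdots B_{d_k}$. We write $\CT$ for the constant term of a Laurent series in $s$.

\begin{definition}\label{def:E}
The algebra $\E$ is generated by $B_d$ $(d\in\Z)$ and $H_m$ $(m\ge1)$. With the notation
\begin{equation}\label{eq:Theta}
\Theta(s)=\sum_{m\ge0}\Theta_ms^m=\exp\sum_{m\ge1}\frac{\kappa_m}{m}H_ms^m,
\end{equation}
the defining relations are
\begin{gather}
[H_m,H_l]=0,\qquad [H_m,B_d]=B_{d+m}-B_{d-m},\label{R1}\\
B[\,g(z_2,z_1)f\,]=\kappa^{-1}\CT\big(g(s^{-1},s)f(s,s^{-1})\Theta(s)\big)\qquad(f\in R_2),\label{R2}\\
W_d:=\big[B_d,\ [B_{d+1},B_{d-1}]+\kappa^{-1}\Theta_2\big]=0.\label{R3}
\end{gather}
\end{definition}

Let $\tE$ be the algebra defined by \eqref{R1} and \eqref{R2} only. Let $\Lambda=\C[H_1,H_2,\dots]$. In either algebra, let $F_k$ be the span of the words containing at most $k$ letters $B_d$, and put $\gr_k=F_k/F_{k-1}$.

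\begin{lemma}\label{lem:span}
The rule $h\otimes P\mapsto hB[P]$ defines surjective maps
\[
\Lambda\otimes\tS_k\longrightarrow\gr_k\tE,\qquad \Lambda\otimes\cS_k\longrightarrow\gr_k\E .
\]
\end{lemma}

\begin{proof}
Relation \eqref{R1} gives
\begin{equation}\label{eq:adH}
[H_m,B[P]]=B[\pi_mP].
\end{equation}
So the $H_m$ can be moved to the left, and the first assertion follows from \eqref{R2}. Modulo $F_2$ we have $W_d\equiv B[(z_1z_2z_3)^d\omega]$. By \eqref{eq:adH}, the image of $f\omega$ in $\gr_3\E$ vanishes for every $f$ in the algebra generated by the $\pi_m$ and $(z_1z_2z_3)^{\pm1}$. By Lemmas \ref{lem:N} and \ref{lem:wheel}(3), these elements $f\omega$ exhaust $\cN$. Now apply Lemma \ref{lem:known}(2).
\end{proof}

\section{{\rm i}Hall algebras of elliptic curves}\label{sec:Hall}

In this section, $X$ is an ordinary elliptic curve over $\F_\ell$ with Frobenius eigenvalues $q_1,q_2$. Thus $q_3=\ell^{-1}$. Put $v=\sqrt\ell$ and $N=|X(\F_\ell)|=(1-q_1)(1-q_2)$, so that $\kappa=N(\ell-1)/\ell$.

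\subsection{Hall algebras and iHall algebras}
Let $\cH$ be the vector space with basis the isomorphism classes $[M]$ of coherent sheaves on $X$. The Euler form depends only on rank and degree, and it is antisymmetric: $\langle(r,d),(r',d')\rangle=rd'-dr'$. Write $M_\eta$ for the middle term of an extension $\eta$, and $F^M_{A,B}$ for the number of subsheaves of $M$ isomorphic to $B$ with quotient isomorphic to $A$. The Hall product, the coproduct and Green's pairing are
\begin{gather*}
[A]\cdot[B]=\frac{v^{\langle A,B\rangle}}{|\Hom(A,B)|}\sum_{\eta\in\Ext^1(A,B)}[M_\eta],\\
\Delta[M]=\sum_{[A],[B]}v^{\langle A,B\rangle}F^M_{A,B}\,[A]\otimes[B],\qquad
\varphi([M],[M'])=\delta_{[M],[M']}\,|\mathrm{Aut}\,M| .
\end{gather*}

The iHall algebra of $X$ is the twisted semi-derived Hall algebra of $1$-periodic complexes of coherent sheaves \cite{LRW23}. The classes of acyclic complexes are central in it, and we set them equal to $1$. The result is an associative algebra $(\cH,*)$. Its product is
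\begin{equation}\label{eq:iHall}
[A]*[B]=v^{-\langle A,B\rangle}\sum_{f\in\Hom(A,B)}\ \frac{1}{|\Ext^1(\Ker f,\Coker f)|}\sum_{\eta\in\Ext^1(\Ker f,\Coker f)}[M_\eta];
\end{equation}
see \cite{LRW23,LR24}, and compare \cite[\S3.3]{LZ25}. The term $f=0$ is $[A]\cdot[B]$. We use two other forms of \eqref{eq:iHall}.

First, there are $F^A_{I,K}F^B_{L,I}|\mathrm{Aut}\,I|$ maps $f$ with kernel $K$, image $I$ and cokernel $L$. For such a map $\langle K,L\rangle-\langle A,B\rangle=\langle I,K\rangle+\langle L,I\rangle$. Hence
\begin{equation}\label{eq:star}
x*y=\sum\varphi(x_{(1)},y_{(2)})\,x_{(2)}\cdot y_{(1)},
\end{equation}
and the sum is finite. This is the iHopf formula of \cite[Proposition 4.1]{LZ25} in our setting.

Second, let $D_1=D^b(X)/[1]$ be the $1$-periodic derived category. Its objects are the sheaves, up to isomorphism, and $\Hom_{D_1}(A,B)=\Hom(A,B)\oplus\Ext^1(A,B)$. The map $\Ext^1(A,B)\to\Ext^1(\Ker f,\Coker f)$ is onto, and the cone of $(f,\eta)$ is the middle term of the image of $\eta$. Therefore
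\begin{equation}\label{eq:cone}
[A]*[B]=|\Hom_{D_1}(A,B)|^{-1/2}\sum_{\psi\in\Hom_{D_1}(A,B)}[\operatorname{cone}\psi];
\end{equation}
this is the derived Hall algebra of \cite{XC13}, see \cite{CLR22}.

Fourier--Mukai equivalences descend to triangle equivalences of $D_1$ \cite{Ke05}. By \eqref{eq:cone}, they act on $(\cH,*)$ by automorphisms. Let $\tau$ be the automorphism given by tensoring with a line bundle of degree one, and let $S$ be the one given by the Poincar\'e bundle. Both permute the stable sheaves. On ranks and degrees, taken up to a common sign, they act by $\tau(r,d)=(r,d+r)$ and $S(r,d)=(d,-r)$. Moreover $S$ interchanges the torsion sheaves with the semistable bundles of degree zero; see \cite[\S1]{BS12}.

\subsection{The spherical iHall algebra}
Define
\[
B_d=\frac1{v\kappa}\sum_{\cL\in\mathrm{Pic}^d(X)}[\cL],\qquad
\Theta_m=v^{-m}\sum_{D\ge0,\ \deg D=m}[\cO_D],
\]
where $D$ runs over effective divisors. In particular $\Theta_0=1$ and $\Theta_m=0$ for $m<0$. The \emph{spherical iHall algebra} $\E_X$ is the subalgebra of $(\cH,*)$ generated by these elements. We recall their behaviour in the ordinary Hall algebra.

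\begin{lemma}[\cite{Ka97,BS12,SV12}]\label{lem:Hall}
The following hold in $(\cH,\cdot)$.
\begin{enumerate}
\item $\Delta\Theta(s)=\Theta(s)\otimes\Theta(s)$, $\ \varphi(\Theta(s),\Theta(s'))=\xi(ss')$, and
\[
\Delta B_d=B_d\otimes1+\sum_{m\ge0}\Theta_m\otimes B_{d-m}.
\]
\item $\Theta(s)\cdot B_d=\sum_{m\ge0}\xi_ms^m\,B_{d+m}\cdot\Theta(s)$.
\item The $\Theta_m$, $m\ge1$, commute and are algebraically independent. For $P\in\cP_k$, we have $B[P]=0$ if and only if $\Sh(P)=0$.
\end{enumerate}
\end{lemma}

The torsion sheaves span a subalgebra of $(\cH,*)$. It is commutative, since the duality $\mathcal Ext^1(-,\cO_X)$ fixes their isomorphism classes and reverses \eqref{eq:iHall}. So we can define $H_m\in\E_X$ by \eqref{eq:Theta}, using the product $*$. In particular $H_1=\frac1{v\kappa}\sum_{x\in X(\F_\ell)}[\cO_x]$. Commutators below are taken for $*$.

\begin{proposition}\label{prop:relations}
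The elements $B_d,H_m\in\E_X$ satisfy \eqref{R1}--\eqref{R3}. Moreover,
\begin{equation}\label{eq:S}
\begin{gathered}
S(B_0)=H_1,\qquad S(H_1)=B_0,\qquad S(B_{\pm1})=B_{\mp1},\\
S(\Theta_2)=\Theta_2+\kappa[B_1,B_{-1}].
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
There are no nonzero maps from a torsion sheaf to a bundle. Using Lemma \ref{lem:Hall}(2) for the first formula, and \eqref{eq:star} with Lemma \ref{lem:Hall}(1) for the second, we get
\[
\Theta(s)*B_d=\sum_m\xi_ms^mB_{d+m}\cdot\Theta(s),\qquad
B_d*\Theta(s)=\sum_m\xi_ms^mB_{d-m}\cdot\Theta(s).
\]
Let $z$ denote the shift $B_d\mapsto B_{d+1}$. Then conjugation by $\Theta(s)$ acts on the $B_d$ as $\xi(sz)/\xi(s/z)$. Taking logarithms gives \eqref{R1}.

A nonzero map from a line bundle $\cL$ to a line bundle has cokernel $\cO_D$. For fixed $\cL$ and $D$ there is one target up to isomorphism, and there are $\ell-1$ maps. Hence \eqref{eq:iHall} gives
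\begin{equation}\label{eq:BB}
B_k*B_l=B_k\cdot B_l+\frac{N(\ell-1)}{\ell\kappa^2}\,\Theta_{l-k}=B_k\cdot B_l+\kappa^{-1}\Theta_{l-k}.
\end{equation}
Together with Lemma \ref{lem:Hall}(3), this proves \eqref{R2}.

The first line of \eqref{eq:S} holds because $H_1$ and the $B_d$ are sums over all stable sheaves of a given class, with the same normalization. By \eqref{eq:BB},
\[
C:=[B_1,B_{-1}]+\kappa^{-1}\Theta_2=B_1\cdot B_{-1}-B_{-1}\cdot B_1 .
\]
The split extensions cancel on the right, as each has coefficient $v^{-2}$ in both products of line bundles. A nonsplit extension of a line bundle of degree $1$ by one of degree $-1$ is semistable, since a destabilizing subbundle would split it. So $C$ is a combination of semistable bundles of rank two and degree zero. Then $S(C)$ and $S(B_0)$ are combinations of torsion sheaves, and they commute. This is \eqref{R3} for $d=0$, and $\tau$ gives it for all $d$.

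Finally, $S(C)=-C+\kappa^{-1}\Theta_2+\kappa^{-1}S(\Theta_2)$. Comparing the terms of rank two gives $S(\Theta_2)=\kappa C$.
\end{proof}

\begin{theorem}\label{thm:Hall}
The map $\E\to\E_X$ sending $B_d\mapsto B_d$ and $H_m\mapsto H_m$ is an algebra isomorphism. For a Weil triple, the maps $\Lambda\otimes\cS_k\to\gr_k\E$ are bijective.
\end{theorem}

\begin{proof}
The map is a surjective homomorphism by Proposition \ref{prop:relations}. By \eqref{eq:iHall}, it sends $F_k$ to combinations of sheaves of rank at most $k$. In view of Lemma \ref{lem:span}, it suffices to show that the map sending $h\otimes P\in\Lambda\otimes\cS_k$ to the rank $k$ component of $h*B[P]$ is injective.

A $*$-monomial in the $\Theta_m$ equals the corresponding Hall monomial plus terms of smaller degree. So $\Lambda$ embeds in the span of the torsion sheaves, by Lemma \ref{lem:Hall}(3). A nonzero map between bundles contributes terms of smaller rank to \eqref{eq:iHall}. Hence the component in question is the Hall product of $h$ with the element $B[P]$ of $(\cH,\cdot)$. For a torsion sheaf $T$ and a bundle $V$, the product $[T]\cdot[V]$ is a nonzero multiple of $[T\oplus V]$ plus sheaves with smaller torsion part. So these products are linearly independent, and Lemma \ref{lem:Hall}(3) finishes the proof.
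\end{proof}

\section{Hall algebra realization of spherical double affine Hecke algebras}\label{sec:DAHA}

We return to an arbitrary admissible triple and put $q=q_1$, $t=q_2^{-1}$, so that $q_3=t/q$. Fix $q^{1/2}$, numbers $b_1,\dots,b_4\in\C^\times$, and $\beta$ with $\beta^2=b_1b_2b_3b_4$. Put
\[
a_r=q^{1/2}b_r,\qquad p(s)=\beta^{-1}\prod_{r=1}^4(1-b_rs).
\]

\subsection{Difference operators}
Let $n\ge0$ and $\I=\{\pm1,\dots,\pm n\}$. Let $x_1,\dots,x_n$ be variables, and let $T_i$ be the shift $x_i\mapsto qx_i$. Set $x_{-i}=x_i^{-1}$, $T_{-i}=T_i^{-1}$, and $y_i=q^{1/2}x_i$ for $i\in\I$. Note that $y_iy_{-i}=q$. Consider
\[
\Omega(s)=\frac{t^{-n}}{(1-q_1)(1-q_2)}\cdot\frac{p(s)}{(1-s^2)(1-q_3s^2)}\prod_{j\in\I}\frac{1-ts/y_j}{1-s/y_j}.
\]
The residues of $\Omega(s)\,ds/s$ at $s=y_i$ and at $s=\epsilon\in\{\pm1\}$ are
\begin{align*}
A_i&=\frac{t^{1-n}}{1-q}\cdot\frac{p(y_i)}{(1-x_i^2)(1-qx_i^2)}\prod_{j\in\I\setminus\{\pm i\}}\frac{1-tx_i/x_j}{1-x_i/x_j},\\
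\phi_\epsilon&=-\frac{t^{-n}p(\epsilon)}{2\kappa}\prod_{j\in\I}\frac{t-\epsilon y_j}{1-\epsilon y_j}.
\end{align*}
Up to a scalar, $\sum_{i\in\I}A_i(T_i-1)$ is the Koornwinder operator with parameters $a_1,\dots,a_4$. Put
\[
\Psi_j(s)=\frac{(1-q_2sy_j)(1-q_3sy_j)}{(1-sy_j)(1-s/y_j)}.
\]
Since $(q_2y_j)^{-1}=q_3y_{-j}$, the product $\prod_{j\in\I}\Psi_j(s)$ is invariant under $s\mapsto s^{-1}$. Define
\begin{align}
\Phi_n(B_d)&=\sum_{i\in\I}y_i^dA_iT_i+\sum_{\epsilon=\pm1}\epsilon^d\phi_\epsilon,\label{eq:PhiB}\\
\Phi_n(\Theta(s))&=\frac{\prod_r(1-b_rs)(1-b_r^{-1}s)}{(1-s^2)\prod_a(1-q_as^2)}\prod_{j\in\I}\Psi_j(s).\label{eq:PhiTheta}
\end{align}
Taking the logarithm of \eqref{eq:PhiTheta} gives
\begin{equation}\label{eq:PhiH}
\Phi_n(H_m)=\frac{q^{m/2}}{1-q^m}\sum_{i\in\I}x_i^m+\mathrm{const}.
\end{equation}

For $\mu\in\Z^n$ let $T^\mu=T_1^{\mu_1}\cdots T_n^{\mu_n}$. Put $\mu_{-i}=-\mu_i$ and
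\[
Y_\mu=\{q^jy_i\mid i\in\I,\ 0\le j<\mu_i\}.
\]
By \eqref{eq:PhiH}, for every rational function $c$,
\begin{equation}\label{eq:eigen}
[\Phi_n(H_m),cT^\mu]=\sum_{y\in Y_\mu}(y^m-y^{-m})\,cT^\mu .
\end{equation}

\begin{proposition}\label{prop:hom}
Formulas \eqref{eq:PhiB} and \eqref{eq:PhiTheta} define a homomorphism $\Phi_n$ from $\E$ to the algebra of $q$-difference operators with rational coefficients.
\end{proposition}

\begin{proof}
Relation \eqref{R1} follows from \eqref{eq:eigen}. We treat the other two in turn.

(i) \emph{The quadratic relation.} Let $j\ne\pm i$ and $u=x_i/x_j$. The function $A_iT_i(A_j)$ is an expression symmetric in $i,j$ times
\begin{equation}\label{eq:pair}
\frac{(1-tu)(qu-t)}{(1-u)(qu-1)}=\frac{qt\,g(y_i,y_j)}{(y_i-y_j)(y_i-qy_j)(qy_i-y_j)}.
\end{equation}
The denominator on the right is antisymmetric in $i,j$. This gives the first of the identities
\begin{equation}\label{eq:exchange}
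\begin{aligned}
g(y_j,y_i)A_iT_i(A_j)&=-g(y_i,y_j)A_jT_j(A_i),\\
g(\epsilon,y_i)\,T_i(\phi_\epsilon)&=-g(y_i,\epsilon)\,\phi_\epsilon .
\end{aligned}
\end{equation}
The second is read off from the two factors $j=\pm i$ of $\phi_\epsilon$.

Let $f\in R_2$ and $F(s)=f(s,s^{-1})$. Expand the left side of \eqref{R2} as a sum over ordered pairs of summands of \eqref{eq:PhiB}. The pairs $(i,j)$ with $j\ne\pm i$, and the pairs $(i,\epsilon)$ and $(\epsilon,i)$, cancel by \eqref{eq:exchange}. The pairs $(i,i)$ vanish since $g(qy,y)=0$. The two pairs $(\epsilon,-\epsilon)$ cancel since $g(1,-1)=-g(-1,1)$. As $T_i(y_{-i})=y_i^{-1}$ and $g(\epsilon,\epsilon)=\epsilon\kappa$, what remains is
\begin{equation}\label{eq:LHS}
\sum_{i\in\I}F(y_i)\,g(y_i^{-1},y_i)A_iT_i(A_{-i})+\sum_\epsilon F(\epsilon)\,\epsilon\kappa\,\phi_\epsilon^2 .
\end{equation}

For the right side, put
\[
G(s)=g(s^{-1},s)\Phi_n(\Theta(s))=\frac{s\,p(s)p(s^{-1})}{1-s^2}\prod_{j\in\I}\Psi_j(s).
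\]
Then $G(s^{-1})=-G(s)$, so the form $FG\,ds/s$ is invariant under $s\mapsto s^{-1}$. Apart from $0$ and $\infty$, it has at most simple poles, at $y_i^{\pm1}$ and $\pm1$. The residue theorem gives
\begin{equation}\label{eq:RHS}
\CT(FG)=-\sum_{i\in\I}F(y_i)\Res_{s=y_i}G\frac{ds}s-\frac12\sum_\epsilon F(\epsilon)\Res_{s=\epsilon}G\frac{ds}s .
\end{equation}
Write $y=y_i$. From the formulas for $A_i$ and $\phi_\epsilon$ we obtain
\begin{gather*}
g(y^{-1},y)A_iT_i(A_{-i})=\frac{q\,y\,p(y)p(y^{-1})(1-q_2y^2)(1-q_3y^2)}{(1-q)^2(1-y^2)^2(1-y^2/q)}\prod_{j\ne\pm i}\Psi_j(y),\\
\epsilon\kappa\,\phi_\epsilon^2=\frac{\epsilon\,p(\epsilon)^2}{4\kappa}\prod_{j\in\I}\Psi_j(\epsilon).
\end{gather*}
The first expression equals $-\kappa^{-1}\Res_{s=y}G\,ds/s$; here one uses $(1-qq_2)(1-qq_3)=\kappa q/(1-q)$. The second equals $-(2\kappa)^{-1}\Res_{s=\epsilon}G\,ds/s$. So \eqref{eq:LHS} is $\kappa^{-1}$ times \eqref{eq:RHS}. This proves \eqref{R2}, and $\Phi_n$ is defined on $\tE$.

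(ii) \emph{The cubic relation.} Assume first that we have a Weil triple. Let $\Pi$ be a polynomial in finitely many variables such that $\Pi(\pi_1,\pi_2,\dots)$ vanishes on $\cW$. Consider
\[
W'=\Pi(\ad H_1,\ad H_2,\dots)W_d\in\tE .
\]
By \eqref{eq:adH} and Lemmas \ref{lem:N} and \ref{lem:span}, $W'$ lies in $F_2\tE$. It maps to zero in $\E$. The map $F_2\tE\to\E$ is injective, by Theorem \ref{thm:Hall} and the equality $\tS_k=\cS_k$ for $k\le2$. Hence $W'=0$.

Suppose that some $T^\mu$ has a nonzero coefficient in $\Phi_n(W_d)$. By \eqref{eq:eigen}, every such $\Pi$ vanishes at the values of the $\pi_m$ on $Y_\mu$. By Lemma \ref{lem:wheel}(2) and lying over, there is a wheel $Z$, with entries in the algebraic closure of $\C(x_1,\dots,x_n)$, such that $\operatorname{div}Z=\operatorname{div}Y_\mu$.

If the entries of $Z$ are not constant, no cancellation occurs in either divisor, so $Z=Y_\mu$. This is impossible, because every constant ratio of two elements of $Y_\mu$ is a power of $q$. If the entries of $Z$ are constant, then $\mu=0$ and $\operatorname{div}Z=0$, contrary to Lemma \ref{lem:wheel}(1). Therefore $\Phi_n(W_d)=0$.

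Finally, the coefficients of $\Phi_n(W_d)$ are rational functions of $q^{1/2}$, $t$, the $b_r$, $\beta$ and the $x_i$. They vanish for a Zariski dense set of triples, and hence identically.
\end{proof}

\subsection{Spherical double affine Hecke algebras}
We recall the DAHA of type $C^\vee C_n$, $n\ge1$, through its faithful polynomial representation \cite{No95,Sa99,Ma03}. Let $W$ be the Weyl group of type $C_n$, acting on $\C[x^{\pm1}]=\C[x_1^{\pm1},\dots,x_n^{\pm1}]$. The affine Weyl group consists of the elements $T^\mu w$ with $\mu\in\Z^n$ and $w\in W$.

The affine roots are $\alpha+k\delta$, where $\alpha$ is a root of $C_n$ and $k\in\Z$. For short $\alpha$ put $c_{\alpha+k\delta}=(1-tq^kx^\alpha)/(1-q^kx^\alpha)$. For $i\in\I$, with $\varepsilon_{-i}=-\varepsilon_i$, put
\begin{align*}
c_{2\varepsilon_i+2k\delta}&=\frac{(1-a_1q^kx_i)(1-a_2q^kx_i)}{1-q^{2k}x_i^2},\\
c_{2\varepsilon_i+(2k+1)\delta}&=\frac{(1-a_3q^kx_i)(1-a_4q^kx_i)}{1-q^{2k+1}x_i^2}.
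\end{align*}
The simple roots are $\alpha_0=\delta-2\varepsilon_1$, $\alpha_j=\varepsilon_j-\varepsilon_{j+1}$ for $0<j<n$, and $\alpha_n=2\varepsilon_n$. Put $t_0=-a_3a_4/q$, $t_n=-a_1a_2$, and $t_j=t$ otherwise. The DAHA $\mathbf H_n$ is generated by $\C[x^{\pm1}]$ and the operators
\[
\sT_j=t_j+c_{\alpha_j}(s_j-1),\qquad 0\le j\le n.
\]
It is spanned by the elements $f\sT_w$, with $f\in\C[x^{\pm1}]$ and $w$ in the affine Weyl group.

Assume that
\begin{equation}\label{eq:cond}
a_1a_2t^j\ne1\qquad(0\le j<n).
\end{equation}
This says exactly that the Poincar\'e polynomial $\mathsf P$ of $W$ is nonzero. We then have the idempotent
\begin{equation}\label{eq:e}
\mathbf e=\mathsf P^{-1}\sum_{w\in W}\sT_w=\mathsf P^{-1}\sum_{w\in W}w\circ\prod_{\alpha>0}c_{-\alpha};
\end{equation}
see \cite[\S5.5]{Ma03}. Similarly, the stabilizer $W_\nu$ of a dominant or antidominant $\nu\in\Z^n$ has an idempotent $\mathbf e_\nu$. The \emph{spherical DAHA} is $\SH_n=\mathbf e\mathbf H_n\mathbf e$. It acts faithfully on $\C[x^{\pm1}]^W$ by $W$-invariant $q$-difference operators, and we identify it with this algebra of operators.

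For $\mu\in\Z^n$ put
\[
C_\mu=\prod_{\alpha}\ \prod_{0\le k<(\mu,\alpha)}c_{\alpha+k\delta},
\]
where $\alpha$ runs over the roots of $C_n$. Then $A_i$ is a nonzero scalar multiple of $C_{\varepsilon_i}$, and $C_{\mu+\nu}=C_\mu\,T^\mu(C_\nu)$ for dominant $\mu,\nu$.

Order $\Z^n$ first by $\sum_{i=1}^n\mu_i$ and then lexicographically. This order is compatible with addition. On dominant weights it is a well-order which refines the dominance order. The \emph{leading term} of a difference operator is its term with largest exponent. If the operator is $W$-invariant, this exponent is dominant.

\begin{lemma}\label{lem:SH}
\begin{enumerate}
\item $\Phi_n(\E)\subset\SH_n$.
\item The leading term of a nonzero element of $\SH_n$ has the form $fC_\mu T^\mu$ with $f\in\C[x^{\pm1}]^{W_\mu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:PhiH}, $\Phi_n(H_m)\in\SH_n$. On $W$-invariant functions $s_0$ acts as $T_{-1}$. Apply \eqref{eq:e}, summing first over the stabilizer of $\varepsilon_1$. We find that $\mathbf e\,x_1^{-d}(\sT_0-t_0)\,\mathbf e$ is a nonzero multiple of $\sum_{i\in\I}y_i^dA_i(T_i-1)$. This operator differs from $\Phi_n(B_d)$ by the function
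\[
\sum_iy_i^dA_i+\sum_\epsilon\epsilon^d\phi_\epsilon .
\]
By the residue theorem, this function is minus the sum of the residues of $s^d\Omega(s)\,ds/s$ at $0$, $\infty$ and $\pm q_3^{-1/2}$. The first two are $W$-invariant Laurent polynomials, and they are constant if $d=0$. The last two are constant, because $\prod_j(1-ts/y_j)/(1-s/y_j)=t^n$ when $s^2=q/t$. Hence $\Phi_n(B_d)\in\SH_n$.

(2) For antidominant $\nu$, let $w_\nu\in T^\nu W$ be the shortest element of $WT^\nu W$. The algebra $\SH_n$ is spanned by the elements $\mathbf ef\sT_{w_\nu}\mathbf e$. Since $\sT_{w_\nu}\mathbf e=\mathbf e_\nu\sT_{w_\nu}\mathbf e$, we may take $f\in\C[x^{\pm1}]^{W_\nu}$.

The inversions of $w_\nu$ are the roots $\alpha+k\delta$ with $1\le k<(\nu,\alpha)$. So $\sT_{w_\nu}$ equals $w_\nu$ times the product of the corresponding functions $c$, written on the left, plus terms from smaller double cosets. By \eqref{eq:e}, the coefficient of $T^\nu$ in $\mathbf ef\sT_{w_\nu}\mathbf e$ is a nonzero multiple of $fC_\nu$. All exponents outside $W\nu$ lie in orbits that are smaller in the dominance order. By $W$-invariance, the leading term of this element has the stated form, with $\mu=-\nu$. Elements with different $\nu$ have different leading exponents, and the claim follows.
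\end{proof}

The proof of (1) also shows that $\Phi_n(B_0)$ is a multiple of the Koornwinder operator plus a constant.

\subsection{The stable limit}
Put $\varpi_k=\varepsilon_1+\dots+\varepsilon_k$ for $k\le n$.

\begin{lemma}\label{lem:top}
Let $P\in\cP_k$, and let $\mu\in\N^n$ with $\sum_i\mu_i=k$. The coefficient of $T^\mu$ in $\Phi_n(B[P])$ is the value of $\Sh(P)$ on $Y_\mu$, times a function independent of $P$. For $\mu=\varpi_k$ it is
\[
\gamma\,C_{\varpi_k}\,\frac{\Sh(P)(y_1,\dots,y_k)}{\prod_{i\ne j}(y_i-qy_j)},
\]
where $1\le i,j\le k$ and $\gamma\in\C^\times$ is independent of $P$.
\end{lemma}

\begin{proof}
The coefficient is a weighted sum of values of $P$ on those orderings of $Y_\mu$ in which each $q^jy_i$ precedes $q^{j+1}y_i$. The same is true of $\Sh(P)(Y_\mu)$, since $g(qy,y)=0$. Any two such orderings are connected by transpositions of adjacent elements $(z,w)$ with different indices $i$. By \eqref{eq:exchange}, such a transposition multiplies the weights in both sums by $-g(w,z)/g(z,w)$. This proves the first assertion. For the second, note that $A_1T_1(A_2)\cdots(T_1\cdots T_{k-1})(A_k)$ is a constant times $C_{\varpi_k}$ times the product of the factors \eqref{eq:pair} over $i<j\le k$.
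\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $(q_1,q_2,q_3)$ be admissible, put $q=q_1$ and $t=q_2^{-1}$, and let $a_1,\dots,a_4\in\C^\times$.
\begin{enumerate}
\item For every $n\ge1$ satisfying \eqref{eq:cond}, the map $\Phi_n:\E\to\SH_n$ is a surjective algebra homomorphism.
\item If $0\ne u\in\E$, then $\Phi_n(u)\ne0$ for all sufficiently large $n$.
\item The maps $\Lambda\otimes\cS_k\to\gr_k\E$ are bijective.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Lemma \ref{lem:SH} and induction on the leading exponent, it suffices to prove the following. For dominant $\mu$ and nonzero $f\in\C[x^{\pm1}]^{W_\mu}$, some element of the image has leading term $fC_\mu T^\mu$. For $\mu=0$ this follows from \eqref{eq:PhiH}, since the power sums generate $\C[x^{\pm1}]^W$.

Let $1\le k\le n$ and $0\ne f\in R_k$. Every wheel contains two elements with ratio $q$. So by Lemma \ref{lem:known}(1) there is $P\in\cP_k$ with
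\[
\Sh(P)=f\prod_{i\ne j}(z_i-qz_j).
\]
All exponents $\mu$ occurring in $\Phi_n(B[P])$ satisfy $\sum_{i=1}^n|\mu_i|\le k$. If $\mu\in\N^n$ has sum $k$ and an entry larger than $1$, then $\Sh(P)$ vanishes on $Y_\mu$. By Lemma \ref{lem:top}, the leading term of $\Phi_n(B[P])$ is therefore
\[
\gamma f(y_1,\dots,y_k)\,C_{\varpi_k}T^{\varpi_k}.
\]

Now write $\mu=\varpi_{k_1}+\dots+\varpi_{k_r}$ with $k_1\ge\dots\ge k_r$, and multiply the corresponding operators in this order. Leading terms multiply. The shift $T^{\varpi_{k'}}$ with $k'\ge k$ preserves the ring of symmetric Laurent polynomials in $x_1,\dots,x_k$. So we obtain the leading term $fC_\mu T^\mu$ for every nonzero $f$ in the ring generated by $\C[x^{\pm1}]^W$ and the symmetric Laurent polynomials in $x_1,\dots,x_{k_j}$, $1\le j\le r$.

The group $W_\mu$ is a product of symmetric groups and one group of type $C$. Its invariants are generated by the power sums of its blocks of variables, and these lie in the ring just described. That ring is therefore $\C[x^{\pm1}]^{W_\mu}$.

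(2), (3) Take a nonzero element $\sum_jh_j\otimes P_j$ of $\Lambda\otimes\cS_k$, with the $h_j$ linearly independent and all $\Sh(P_j)\ne0$. Let $u\in\sum_jh_jB[P_j]+F_{k-1}$ and $n\ge k$. Elements of $F_{k-1}$ do not contribute to the coefficient of $T^{\varpi_k}$ in $\Phi_n(u)$. By Lemma \ref{lem:top}, this coefficient is a nonzero function times
\[
\sum_j\Phi_n(h_j)\,\Sh(P_j)(y_1,\dots,y_k).
\]
Suppose that the $h_j$ involve only $H_1,\dots,H_M$, and let $n\ge k+M$. By \eqref{eq:PhiH}, the functions $\Phi_n(H_1),\dots,\Phi_n(H_M)$ are algebraically independent over $\C(x_1,\dots,x_k)$. So the sum is nonzero. In particular $u\ne0$, which proves (3). By Lemma \ref{lem:span}, every nonzero element of $\E$ is such a $u$, which proves (2).
\end{proof}

Combining this with Theorem \ref{thm:Hall}, we obtain the following.

\begin{corollary}\label{cor:limit}
Assume \eqref{eq:cond} for all $n$. The subalgebra of $\prod_{n\ge1}\SH_n$ generated by the sequences $(\Phi_n(B_d))_n$ and $(\Phi_n(H_m))_n$ is isomorphic to $\E$, and it maps onto every factor. Up to isomorphism, it is independent of $a_1,\dots,a_4$ and symmetric in $q,\,t^{-1},\,t/q$. If $q$ and $t^{-1}$ are the Frobenius eigenvalues of an ordinary elliptic curve $X$, it is the spherical iHall algebra of $X$.
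\end{corollary}

\section{Modular symmetries and characters}\label{sec:modular}

\subsection{The action of the modular group}

\begin{lemma}\label{lem:four}
The algebra $\E$ is generated by $B_0,B_1,H_1,\Theta_2$. Each $B_d$ and $H_m$ is a noncommutative polynomial in these four elements whose coefficients are rational functions of $q_1,q_2$, the same for all admissible triples.
\end{lemma}

\begin{proof}
The relation $B_{d+1}=B_{d-1}+[H_1,B_d]$ gives all the $B_d$. We have $\Theta_1=\kappa H_1$. For $m\ge0$, relation \eqref{R2} with $f=z_1^m+z_2^m$ expresses $\Theta_{m+3}$ through the $B_d$ and the $\Theta_j$ with $j<m+3$.
\end{proof}

\begin{theorem}\label{thm:modular}
For every admissible triple, $\E$ has automorphisms $\tau$ and $S$, given by $\tau(B_d)=B_{d+1}$, $\tau(H_m)=H_m$, and by \eqref{eq:S}. They satisfy $S^2=(S\tau)^3=1$, so they define an action of $PSL_2(\Z)$.
\end{theorem}

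\begin{proof}
For a Weil triple we use Theorem \ref{thm:Hall}. The automorphisms $\tau$ and $S$ of $(\cH,*)$ preserve $\E_X$, by \eqref{eq:S} and Lemma \ref{lem:four}. The equivalences inducing $S^2$ and $(S\tau)^3$ act on ranks and degrees by $\pm1$. Up to a shift, they permute the line bundles of each degree and restrict to autoequivalences of the category of torsion sheaves. So they also permute the sheaves $\cO_D$ of each degree, which are the torsion sheaves with multiplicity-free top. Hence they fix all $B_d$ and $\Theta_m$.

By Lemma \ref{lem:four}, the theorem amounts to the vanishing in $\E$ of a list of noncommutative polynomials in the four generators, with coefficients that are fixed rational functions of $q_1,q_2$. Their images under each $\Phi_n$ vanish for all Weil triples, and hence identically. By Theorem \ref{thm:main}(2), they vanish in $\E$ for every admissible triple.
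\end{proof}

Since $S(H_1)=B_0$, the operators $\Phi_n(S(H_m))$, $m\ge1$, form a commuting family which contains the Koornwinder operator up to a scalar and a constant; compare \cite{vD95}. In the iHall algebra, this family consists of combinations of semistable bundles of degree zero.

\subsection{One-dimensional representations}
The points $b=(b_1,\dots,b_4,\beta)$ form a maximal torus of $\mathrm{Spin}_8$. The characters of the three $8$-dimensional representations are
\[
\chi_v=\sum_r(b_r+b_r^{-1}),\qquad \chi_s=\frac{p(-1)+p(1)}2,\qquad \chi_c=\frac{p(-1)-p(1)}2 .
\]
Let $\chi_{\mathrm{ad}}$ be the adjoint character. These four functions freely generate the complexified character ring of $\mathrm{Spin}_8$.

\begin{theorem}\label{thm:triality}
The abelianization of $\E$ is isomorphic to the complexified character ring of $\mathrm{Spin}_8$, by
\[
\kappa B_0\mapsto\chi_s,\quad\kappa B_1\mapsto\chi_c,\quad\kappa H_1\mapsto\chi_v,\quad\Theta_2\mapsto\chi_{\mathrm{ad}}+1+q_1+q_2+q_3 .
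\]
The group $PSL_2(\Z)$ acts on it through $SL_2(\F_2)\cong\mathfrak S_3$, by triality. Every one-dimensional representation of $\E$ is $\Phi_0$ for some $b$, and $b$ is unique up to the Weyl group.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:hom} with $n=0$, each $b$ gives a one-dimensional representation $\Phi_0$. By \eqref{eq:PhiB} and \eqref{eq:PhiTheta}, its values on $\kappa B_0,\kappa B_1,\kappa H_1,\Theta_2$ are
\[
-\chi_s,\qquad\chi_c,\qquad-\chi_v,\qquad\chi_{\mathrm{ad}}+1+q_1+q_2+q_3 .
\]
Translating $b$ by a suitable central element removes the two signs. These functions are algebraically independent, so the first and last assertions follow from Lemma \ref{lem:four}. In the abelianization $B_{d+2}=B_d$. Hence $\tau$ interchanges $B_0$ and $B_1$ and fixes $H_1$, while $S$ interchanges $B_0$ and $H_1$ and fixes $B_1$. Both fix $\Theta_2$.
\end{proof}

\begin{example}
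Take $f=1$ in \eqref{R2} and apply $\Phi_0$. The left side becomes $\kappa\,\Phi_0(B_0)\Phi_0(B_1)=-\kappa^{-1}\chi_s\chi_c$. The right side is $\kappa^{-1}$ times the coefficient of $s^3$ in $\prod_r(1-b_rs)(1-b_r^{-1}s)/(1-s^2)$. So this relation states that the tensor product of the two half-spin representations of $\mathrm{Spin}_8$ is $\C^8\oplus\bigwedge^3\C^8$.
\end{example}

\begin{remark}
Supersingular curves are not covered, because Lemmas \ref{lem:N} and \ref{lem:wheel} use the multiplicative independence of $q_1$ and $q_2$. For the same reason, Theorem \ref{thm:main} is stated only for admissible $(q,t)$. The four Askey--Wilson parameters are subject to no condition other than \eqref{eq:cond}.
\end{remark}

\begin{remark}
We have not constructed the elliptic analogues of the embedding and the coproduct of \cite{LZ25}. A coherent sheaf of positive rank has infinitely many subsheaves, so these maps would take values in completions of the elliptic Hall algebra. The three kinds of terms in \eqref{eq:PhiB}, with shifts $T_i$, $T_i^{-1}$ and no shift, mirror the three terms in the coproduct of a generator of an iquantum group. We expect that $\Phi_n$ is the composite of such a coproduct with the tensor product of $\Phi_0$ and the homomorphism of \cite{SV11}.
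\end{remark}

\end{document}
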